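\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[text={15cm,23cm}]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\rmd}{\mathrm d}
\newcommand{\rme}{\mathrm e}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sS}{\mathsf S}
\newcommand{\sC}{\mathsf C}

\begin{document}
\title{Extreme eigenvalues of Jacobi $\beta$-ensembles\\ at positive temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
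\maketitle

\begin{abstract}
The Jacobi $\beta$-ensemble is the ground state of an interacting quantum gas whose excited states are the multi-variable Jacobi polynomials. For every $\beta>0$, the joint limit law of the extreme particles in the Gibbs state of this gas is found at a soft edge, at the temperature scale where the Tracy--Widom law ceases to hold. The same limit is obtained for the harmonically trapped Calogero gas. It is characterised by an explicit convergent series for all moments of its Laplace transform. The proof rests on an exact factorisation of the position operator, valid for every $N$.

For $\beta\geq2$ the tail of the limit law is computed with its constant, and the law is shown to interpolate between the Tracy--Widom and Gumbel distributions.
\end{abstract}

\section{Introduction}

For $\beta>0$ and $\alpha_1,\alpha_2>-1$, the Jacobi $\beta$-ensemble is the probability density
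\begin{equation}\label{eq:jbe}
w(\mathbf x)=\mathrm{const}\prod_{i=1}^Nx_i^{\alpha_1}(1-x_i)^{\alpha_2}\prod_{i<j}|x_i-x_j|^\beta,\qquad \mathbf x\in[0,1]^N.
\end{equation}
We write $\phi_1\leq\dots\leq\phi_N$ for the ordered coordinates. When $\alpha_1,\alpha_2$ are fixed both edges of the spectrum are hard. For integer $\alpha_1$, Winn \cite{Winn} expressed the law of $\phi_1$ through a multi-variable Jacobi polynomial and found its two-term asymptotics; see \cite{FRS} for later work. When $\alpha_1,\alpha_2$ are proportional to $N$ the edges are soft, and the Tracy--Widom $\beta$ law of \cite{RRV} appears \cite{Johnstone,HM}.

These are results about a ground state. Put $x_i=\sin^2(\vartheta_i/2)$. Then \eqref{eq:jbe} is the law of the positions in the ground state of the Calogero--Sutherland Hamiltonian
\[
\sum_i\Big(-\frac{\partial^2}{\partial\vartheta_i^2}+\frac{\alpha_1^2-\frac14}{4\sin^2\frac{\vartheta_i}2}+\frac{\alpha_2^2-\frac14}{4\cos^2\frac{\vartheta_i}2}\Big)
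+\frac{\beta(\beta-2)}8\sum_{i<j}\sum_\pm\frac1{\sin^2\frac{\vartheta_i\pm\vartheta_j}2}.
\]
The excited states are obtained on multiplying by the multi-variable Jacobi polynomials $J_\lambda$, where $\lambda$ is a partition with at most $N$ parts \cite{Lassalle,BF}. Their excitation energies are
\begin{equation}\label{eq:energy}
\cE_\lambda=\sum_i\lambda_i\big(\lambda_i+\alpha_1+\alpha_2+1+\beta(N-i)\big).
\end{equation}
Hence, at temperature $\cT$, the particles have the density
\begin{equation}\label{eq:gibbs}
\mathrm{const}\sum_\lambda\rme^{-\cE_\lambda/\cT}\,\frac{J_\lambda(\mathbf x)^2}{\|J_\lambda\|_{L^2(w)}^2}\,w(\mathbf x).
\end{equation}
We call this the \emph{Jacobi gas}. Here $\beta$ is a coupling constant, and $\cT=0$ gives back \eqref{eq:jbe}. The \emph{Calogero gas} is defined by the same formula with $w\propto\prod\rme^{-x_i^2/2}\prod_{i<j}|x_i-x_j|^\beta$ on $\R^N$, the multi-variable Hermite polynomials in place of $J_\lambda$, and $\cE_\lambda=|\lambda|$.

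For $\beta=2$ the particles are free fermions, and \eqref{eq:gibbs} can be studied with determinants. Our aim is to find the law of the extreme particles for arbitrary $\beta$.

We first describe the limit. For $x,x'>0$ let
\[
p_t(x,x')=\frac{\rme^{-(x-x')^2/4t}-\rme^{-(x+x')^2/4t}}{\sqrt{4\pi t}},
\]
and let $p_t=0$ if an argument is negative. The symbol $\circ$ in place of an argument means the derivative in that argument at $0+$. Thus $p_t(\circ,\circ)=1/(2\sqrt\pi\,t^{3/2})$. The Feynman--Kac kernel of $\partial_x^2+(2/\beta-1)x$ on the half-line is
\begin{equation}\label{eq:G}
G_t(x,x')=\sum_{n\geq0}\Big(\frac2\beta-1\Big)^n\!\int p_{s_1}(x,x_1)\,x_1\,p_{s_2-s_1}(x_1,x_2)\cdots x_n\,p_{t-s_n}(x_n,x')\,\rmd^n\mathbf x\,\rmd^n\mathbf s,
\end{equation}
with $0<s_1<\dots<s_n<t$. Given $t_1,\dots,t_m>0$ with sum $t$, cut $(0,t)$ into consecutive intervals of these lengths. A \emph{jump} is a pair $(s,k)\in(0,t)\times\R$. To one of the intervals, say $(s_0,s_{n+1})$, containing the jumps $(s_1,k_1),\dots,(s_n,k_n)$ in order of time, attach the number
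\[
\int G_{s_1-s_0}(\circ,x_1)\,G_{s_2-s_1}(x_1+k_1,x_2)\cdots G_{s_{n+1}-s_n}(x_n+k_n,\circ)\,\rmd^n\mathbf x,
\]
which is $G_{s_1-s_0}(\circ,\circ)$ if $n=0$. Let $\cW$ be the product of these $m$ numbers, and define
\begin{equation}\label{eq:Phi}
\Phi_{\beta,T}(t_1,\dots,t_m)=\sum_{r\geq0}\frac{(2/\beta)^r}{r!}\int\cW\big(\{(s_j,-k_j),(s_j',k_j)\}_{j=1}^r\big)\prod_{j=1}^r\frac{k_j\,\rmd k_j\,\rmd s_j\,\rmd s_j'}{1-\rme^{-k_j/T}}.
\end{equation}
The integral is over $0<s_j<s_j'<t$ and $k_j\in\R$. At $T=0$ the factor $k/(1-\rme^{-k/T})$ means $\max\{k,0\}$.

The scaling of the Jacobi gas uses the quantities
\begin{gather}
\nu=\beta N+\alpha_1+\alpha_2,\qquad z=\frac{\beta N/2+\alpha_1}\nu,\qquad\theta=\frac{\beta N}{2\nu},\notag\\
\xi_\pm=\Big(\sqrt{z(1-\theta)}\pm\sqrt{\theta(1-z)}\Big)^2,\qquad h^3=\frac{\nu(\xi_+-\xi_-)^2}{8\beta\,\xi_-(1-\xi_-)}.\label{eq:h}
\end{gather}

\begin{theorem}\label{thm:main}
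Let $\beta>0$ and $T\geq0$. There is a constant $c_\beta>0$ such that \eqref{eq:Phi} converges absolutely for $t_1+\dots+t_m<c_\beta/(1+T)$, and there is an infinite random real sequence $a_1\geq a_2\geq\cdots$, unique in law, such that
\begin{equation}\label{eq:laplace}
\E\prod_{i=1}^m\sum_j\rme^{t_ia_j}=\Phi_{\beta,T}(t_1,\dots,t_m)
\end{equation}
for all $m$ and all such $t_i$. As $N\to\infty$, the following limits hold in distribution, jointly for any finite set of indices $j$.
\begin{enumerate}
\item In the Jacobi gas, if $\alpha_1/N$ and $\alpha_2/N$ stay in a compact subset of $(0,\infty)$ and $\cT/(\nu h)\to T$, then
\[
\frac{4h^2}{\xi_+-\xi_-}\,(\xi_--\phi_j)\longrightarrow a_j.
\]
\item In the Calogero gas, if $\cT/N^{1/3}\to T$, then
\[
N^{1/6}\big(\sqrt{2/\beta}\,\phi_{N+1-j}-2\sqrt N\big)\longrightarrow a_j.
\]
\end{enumerate}
\end{theorem}

The largest particles of the Jacobi gas are covered by the reflection $x\mapsto1-x$. Note that $h\asymp N^{1/3}$ and $\nu h\asymp N^{4/3}$.

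\begin{corollary}\label{cor:main}
The law of $(a_j)$ is continuous in $T$, is the Airy$_\beta$ process at $T=0$, and is different for different $T$. In particular, the Jacobi gas has Tracy--Widom fluctuations whenever $\cT=o(N^{4/3})$, and its edge process is no longer Airy$_\beta$ when $\cT\asymp N^{4/3}$.
\end{corollary}

For $\beta\geq2$ we can also describe the other end of the family.

\begin{theorem}\label{thm:tail}
Let $\beta\geq2$. For fixed $T>0$,
\begin{equation}\label{eq:tail}
\Prob(a_1>A)\sim\frac{T^{3/2}}{\sqrt{2\pi\beta}}\exp\Big(\frac\beta{24T^3}-\frac{\beta A}{2T}\Big),\qquad A\to\infty.
\end{equation}
For fixed $u\in\R$,
\[
\lim_{T\to\infty}\Prob\Big(\frac{\beta a_1}{2T}-\log\frac{T^{3/2}}{\sqrt{2\pi\beta}}\leq u\Big)=\exp(-\rme^{-u}).
\]
\end{theorem}

We do not prove Theorem \ref{thm:tail} for $\beta<2$, and we do not treat the hard edge at positive temperature.

At $\beta=2$ the Calogero gas is the matrix model of Moshe, Neuberger and Shapiro \cite{MNS}. Johansson \cite{Johansson} found the transition from Gumbel to Tracy--Widom in its grand canonical version, and Liechty and Wang \cite{LW} treated fixed $N$; see also Dean, Le Doussal, Majumdar and Schehr \cite{DLMS}. So for $\beta=2$ our $a_1$ has Johansson's distribution, the Fredholm determinant of the finite-temperature Airy kernel. Betea and Bouttier \cite{BB} found that distribution for the cylindric Plancherel measure. All of these works rely on free fermions. St\'ephan \cite{Stephan} has argued that short-range interactions become negligible at an edge, and singles out the inverse-square interaction as an exception. Theorem \ref{thm:main} identifies the edge law of this exceptional class at positive temperature.

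Several parts of our method have precedents. The use of high moments at an edge goes back to Soshnikov \cite{Sosh}, and we pass from Laplace transforms to point processes as in Sodin \cite{Sodin}. At $T=0$, Brownian formulae for the left-hand side of \eqref{eq:laplace} are due to Gorin and Shkolnikov \cite{GS}, to Gorin, Xu and Zhang \cite{GXZ}, who use Dunkl operators, and to Xu \cite{Xu}. The last is the closest to ours. It obtains non-negative Brownian bridges with paired jumps and area weights from the operator of Nazarov and Sklyanin \cite{NS}, whose path expansion was developed by Moll \cite{Moll}. We claim no novelty for the form of \eqref{eq:Phi} at $T=0$. Traces over a bosonic Fock space were used by Koshida \cite{Koshida} for periodic Macdonald processes. The main new steps here are the factorisation in Proposition \ref{prop:factor}, which may be viewed as an operator analogue of the bidiagonal model of Edelman and Sutton \cite{ES}, and the estimates of Section \ref{sec:asym}, which control it in highly excited states.

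Section \ref{sec:tools} sets up the algebra, and Section \ref{sec:finite} contains the calculations at finite $N$. The asymptotic formula for moments is proved in Section \ref{sec:asym}, and Theorem \ref{thm:main} is deduced in Section \ref{sec:main}. Corollary \ref{cor:main} and Theorem \ref{thm:tail} are proved in Section \ref{sec:explicit}.

\section{Dunkl operators and Jack polynomials}\label{sec:tools}

Throughout, $g=\beta/2$. The constants $C,c>0$ depend only on $\beta$ and, for the Jacobi gas, on the compact set in Theorem \ref{thm:main}.

\subsection{The Dunkl operator in terms of power sums}

Let $V$ be the space of real polynomials in $x_1,\dots,x_N$ that are symmetric in $x_2,\dots,x_N$, and $V_d$ its homogeneous part of degree $d$. With $s_{1j}$ the transposition of $x_1$ and $x_j$, define operators on $V$ by
\[
y=\text{multiplication by }x_1,\quad\cD=\frac\partial{\partial x_1}+g\sum_{j>1}\frac{1-s_{1j}}{x_1-x_j},\quad Y=\cD y,\quad\sS=1+\sum_{j>1}s_{1j}.
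\]
The Dunkl operator $\cD$ is formally skew-symmetric for the weight $\prod_{i<j}|x_i-x_j|^\beta$ \cite{DX}.

Let $\Lambda=\R[\mathsf p_1,\mathsf p_2,\dots]$ and $\cV=\Lambda[x_1]$. Substituting power sums for the $\mathsf p_k$ identifies $\cV$ with $V$ in degrees less than $N$. For $k\geq1$ put $A_k=k\,\partial/\partial\mathsf p_k$ and $A_{-k}=g\mathsf p_k$, so that $[A_k,A_{-k}]=gk$. Give $\Lambda$ the inner product for which $\|1\|=1$ and $A_k^*=A_{-k}$. The Jack polynomials $P_\lambda$ with parameter $1/g$ are orthogonal for it \cite[Ch.~VI]{Mac}, and we normalise them to be orthonormal. Give $\cV=\bigoplus_kx_1^k\Lambda$ the direct sum inner product. Then $y^*y=1$, and $\Pi=1-yy^*$ is the projection onto $\Lambda$.

For $F\in\Lambda$ we have $\partial F/\partial x_1=\sum_{k\geq1}x_1^{k-1}A_kF$. Expanding $(x_1^n-x_j^n)/(x_1-x_j)$ as a geometric sum then gives
\begin{equation}\label{eq:YL}
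Y=gN+L,\qquad\cD=y^*(Y+g-1),\qquad\sS=g^{-1}\Pi(Y+g-1),
\end{equation}
where
\begin{equation}\label{eq:L}
L(x_1^nF)=(1-g)(n+1)x_1^nF+\sum_{k\geq-n,\ k\neq0}x_1^{n+k}A_kF.
\end{equation}
The operator $L$ is symmetric, preserves degree and does not depend on $N$. Up to normalisation and an additive constant it is the Lax operator of \cite{NS}. Its relation to Dunkl operators is explained in \cite{SV}.

\subsection{An orthogonal decomposition}

For a partition $\mu$ let $r(\mu)$ be the larger of its first part and its number of parts. The following lemma is close to results of Mickler and Moll \cite{MM}.

\begin{lemma}\label{lem:decomp}
There is an orthogonal decomposition $\cV=\bigoplus_\mu\cV_\mu$ into $L$-invariant subspaces of degree $|\mu|$, with $P_\mu\in\cV_\mu$ and $\|L|_{\cV_\mu}\|\leq C(1+r(\mu))$. The operator $y$ maps $\cV_\mu$ into the sum of the spaces whose partition has one more box than $\mu$ and contains it.
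\end{lemma}

\begin{proof}
We use these facts about the non-symmetric Jack polynomials $E_\eta$, which form a basis indexed by $\eta\in\mathbb N_0^N$ (see \cite{KS}, and \cite{DX} for our conventions).
\begin{itemize}
\item The span $W_\mu$ of the $E_\eta$, with $\eta$ a rearrangement of $\mu$, is invariant under permutations and contains $P_\mu$.
\item $YE_\eta=(\mu_i+g(N-i)+1)E_\eta$, where $i$ is the first index with $\mu_i=\eta_1$.
\item Up to a cyclic permutation of the variables, $x_1E_\eta$ is $E_{(\eta_2,\dots,\eta_N,\eta_1+1)}$.
\end{itemize}
Take $N$ larger than the degree and set $\cV_\mu=V\cap W_\mu$. It is a sum of eigenspaces $\cV_{\mu,i}$ of $L$ with the distinct eigenvalues $\mu_i+1-gi$. This gives the norm bound. Also $y\cV_{\mu,i}$ lies in the space indexed by $\mu$ with a box added in row $i$.

Suppose the $\cV_\mu$ are orthogonal in degree $d-1$. Then so are the $\cV_{\mu,i}$, since $L$ is symmetric. So the degree $d$ part of $\cV=\Lambda\oplus y\cV$ is the orthogonal sum of the lines $\R P_\lambda$ and the spaces $y\cV_{\mu,i}$. Each summand lies in a single $\cV_\lambda$. By induction the decomposition is orthogonal and independent of $N$.
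\end{proof}

Put $\cG_\rho=\bigoplus_{r(\mu)\leq\rho}\cV_\mu$. Then $L$ and $y^*$ preserve $\cG_\rho$, and $y\cG_\rho\subset\cG_{\rho+1}$.

\section{Calculations for finite $N$}\label{sec:finite}

\subsection{Factorisation of the position operator}

For $F\in V_d$, let $UF$ be the unique element of $F+V_{<d}$ that is orthogonal to $V_{<d}$ in $L^2(w)$. Then $U$ commutes with $\sS$, and $UP_\lambda$ is a multiple of the Jacobi or Hermite polynomial with index $\lambda$ \cite{Lassalle,BF}. We compute $X=U^{-1}yU$.

\begin{proposition}\label{prop:factor}
For the Calogero gas, $X=y+\cD$. For the Jacobi gas,
\begin{equation}\label{eq:X}
X=\big(y+(1-y\Theta)Z\big)\big(1+(1-Z)\Theta\big),\qquad Z=\frac{Y+\alpha_1}{2Y+\alpha_1+\alpha_2},
\end{equation}
where $\Theta:V_d\to V_{d-1}$ is the unique solution of
\begin{equation}\label{eq:Theta}
Y\Theta+\Theta Y+(\alpha_1+\alpha_2)\Theta=\cD.
\end{equation}
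\end{proposition}

\begin{proof}
In the Calogero case $\cD$ and $y-\cD$ are adjoint in $L^2(w)$. So they map $UV_d$ into $UV_{d-1}$ and $UV_{d+1}$ respectively. Comparing leading terms, $\cD U=U\cD$ and $(y-\cD)U=Uy$, as required.

In the Jacobi case, recall that $Y$ is diagonalisable with eigenvalues at least $1$. Hence $Z$ is defined and \eqref{eq:Theta} has a unique solution. Let $U_0=U,U_1,U_2$ be the orthogonalisation maps for the weights $w_0=w$, $w_1=x_1w$ and $w_2=(1-x_1)w$. Put $(F,F')_i=\int U_iF\,U_iF'\,w_i$. Let $u_i$ be the part of $U_i$ that lowers degree by one, and define $\Theta=u_2-u_1$.

Integration by parts gives, for $F,F'\in V$,
\[
\int\big((Y+\alpha_1)F\big)F'\,w_2=\int F\,\big((Y+\alpha_2-\cD)F'\big)\,w_1.
\]
Neither operator raises degree, so
\[
(Y+\alpha_1)U_1=U_2(Y+\alpha_1),\qquad(Y+\alpha_2-\cD)U_2=U_1(Y+\alpha_2).
\]
Subtracting the parts of degree $-1$ of these two identities gives \eqref{eq:Theta}. We also obtain $((Y+\alpha_1)F,F')_2=(F,(Y+\alpha_2)F')_1$. Thus $(Y+\alpha_1)(Y+\alpha_2)$ is symmetric for both inner products. On $V_d$ the operator $Y$ is a polynomial in this product, because $(t+\alpha_1)(t+\alpha_2)$ is injective for $t\geq1$. So $Y$ is symmetric for both, and
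\begin{equation}\label{eq:12}
(F,F')_1=\big(F,Z(1-Z)^{-1}F'\big)_2.
\end{equation}

By orthogonality there are operators $Q_i$ of degree $0$ and $B_i$ of degree $-1$ with
\[
yU_1=U(y+Q_1),\qquad(1-y)U_2=U(-y+Q_2),\qquad U=U_i(1+B_i).
\]
Comparing sub-leading terms, $Q_1+Q_2=1-y\Theta$ and $B_1-B_2=\Theta$. Evaluating $\int UF\,U_iF'\,w_i$ in two ways gives
\[
(F,F')_i=(F,Q_iF')_0,\qquad(B_1F,F')_1=(F,yF')_0=-(B_2F,F')_2.
\]
With \eqref{eq:12}, these say that $Q_1=Q_2Z(1-Z)^{-1}$ and $B_2=-Z(1-Z)^{-1}B_1$. Therefore $Q_1=(1-y\Theta)Z$ and $B_1=(1-Z)\Theta$. Finally $X=(y+Q_1)(1+B_1)$.
\end{proof}

\subsection{Moments in an eigenstate}

For the Jacobi gas set
\[
f(x)=\frac{\xi_+-x}{\xi_+-\xi_-},\qquad\omega(x)=\frac{x(1-x)}{\xi_-(1-\xi_-)},\qquad T_N=\frac\cT{\nu h}.
\]
For the Calogero gas set $f(x)=\frac12+x/(4\sqrt{gN})$, $\omega=1$, $h=N^{1/3}$ and $T_N=\cT/h$. In both cases the rescaled position of Theorem \ref{thm:main} is $a=4h^2(f(x)-1)$. We study
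\[
\Sigma_\ell=\sum_{j=1}^N\omega(x_j)f(x_j)^\ell.
\]
On symmetric polynomials, multiplication by $\Sigma_\ell$ is $\sS\,\omega(y)f(y)^\ell$. The $UP_\lambda$ are orthogonal in $L^2(w)$, so the expectation in the eigenstate $\lambda$ is
\begin{equation}\label{eq:eigen}
\E_\lambda\prod_{i=1}^m\Sigma_{\ell_i}=\Big\langle P_\lambda,\ \prod_{i=1}^m\big(\sS\,\omega(X)f(X)^{\ell_i}\big)P_\lambda\Big\rangle,
\end{equation}
with the inner product of $\cV$, provided $|\lambda|+\sum(\ell_i+2)<N$.

\subsection{Simplifying the Gibbs weights}

From now on $T_N$ is bounded. Put $\tau=T_Nh$ and $q=\rme^{-1/\tau}$, and let $\Prob_q$ be the law on all partitions proportional to $q^{|\lambda|}$. A part $j$ occurs with probability $q^j$, and $\Prob_q$ is invariant under conjugation. Hence
\begin{equation}\label{eq:r}
\Prob_q(r(\lambda)\geq k)\leq2(1+\tau)q^k.
\end{equation}

\begin{lemma}\label{lem:tv}
The law of $\lambda$ in \eqref{eq:gibbs} is within $o(1)$, in total variation, of $\Prob_q$ conditioned on $|\lambda|\leq N^{3/4}$.
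\end{lemma}

\begin{proof}
We may assume $\tau>0$. Both weights $\rme^{-\cE_\lambda/\cT}$ and $q^{|\lambda|}$ are at most $\rme^{-c|\lambda|/\tau}$, and both have total mass at least $1$. There are at most $\rme^{3\sqrt d}$ partitions of $d$. So, for a large constant $K$, partitions with $|\lambda|>K\tau h$ have total weight $o(1)$ in both. Note that $K\tau h=O(N^{2/3})$. For the remaining partitions the two weights agree in the Calogero case. In the Jacobi case, \eqref{eq:energy} gives
\[
\Big|\frac{\cE_\lambda}\cT-\frac{|\lambda|}\tau\Big|=\frac1{\nu\tau}\Big|\sum_i\lambda_i(\lambda_i+1-\beta i)\Big|\leq\frac{CKh\,r(\lambda)}N.
\]
This is bounded, and it is $o(1)$ when $r(\lambda)\leq h^{3/2}$. Now use \eqref{eq:r}.
\end{proof}

We write $\E^\circ$ for expectation when the eigenstates are mixed with this conditioned law. It suffices to prove Theorem \ref{thm:main} under $\E^\circ$.

\section{Asymptotic formula for moments}\label{sec:asym}

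\begin{theorem}\label{thm:moments}
Let $T_N\to T$ and $\ell_i/(4h^2)\to t_i>0$, where $\sum t_i<c/(1+T)$. Then
\[
\E^\circ\prod_{i=1}^m\Sigma_{\ell_i}\longrightarrow\Phi_{\beta,T}(t_1,\dots,t_m).
\]
The constant $c$ does not depend on $m$.
\end{theorem}

We first prove this with $f(X)$ replaced by the simpler operator
\[
M_*=M_0+\varepsilon L,\qquad M_0=\frac{2+y+y^*}4,\qquad\varepsilon=\frac1{4gh^3},
\]
and then justify the replacement. For an operator $O$ on $\Lambda$ write $\langle O\rangle_q=\sum_\lambda\Prob_q(\lambda)\langle P_\lambda,OP_\lambda\rangle$. Put
\[
\Psi=\Big\langle\prod_{i=1}^mh^3\,\Pi M_*^{\ell_i}\Pi\Big\rangle_q,\qquad\ell=\sum_i\ell_i,\qquad\Omega=\prod_{i=1}^mh^3\ell_i^{-3/2}.
\]

\subsection{Preliminary results}

The functional $\langle\cdot\rangle_q$ is the normalised trace against $q^{\deg}$, so it may be computed in the basis of monomials in the $\mathsf p_k$. Moving one factor around the trace gives Wick's rule: the value on a product of the $A_k$ is the sum over pairings of the products of the two-point values. The only non-zero two-point values are
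\begin{equation}\label{eq:wick}
\langle A_kA_{-k}\rangle_q=\frac{gk}{1-q^k}=g\max\{k,0\}+\frac{g|k|}{\rme^{|k|/\tau}-1},\qquad k\neq0.
\end{equation}

By \eqref{eq:L}, $\Psi$ is therefore $h^{3m}$ times a sum over paths of $\ell$ steps on $\mathbb N_0$. A path records the power of $x_1$. It starts at $0$ and is at $0$ at the end of each of $m$ consecutive blocks, of lengths $\ell_1,\dots,\ell_m$. An \emph{unmarked} step is $-1,0$ or $1$, with weight $\frac14,\frac12$ or $\frac14$. A \emph{marked} step has weight $\varepsilon$ and is of one of two kinds. It may be a \emph{stay} at a height $n$, with the further weight $(1-g)(n+1)$. Or it belongs to a \emph{pair}, made of a jump $-k$ and a later jump $k$, which together have the further weight \eqref{eq:wick}. We call a pair \emph{cold} or \emph{hot} according as the first or second summand of \eqref{eq:wick} is used.

Let $S_n$ be the random walk with the unmarked step distribution, started at $0$.

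\begin{lemma}\label{lem:walk}
Let $1\leq u,v\leq n\leq h^2$ and $k\in\mathbb Z$. Let $E$ be the event that $S_n=k$, that $S_j\geq0$ for $j<u$, and that $S_{n-j}\geq S_n$ for $j<v$. Then
\[
\E\Big[\mathbf 1_E\exp\Big(\max_{j\leq n}|S_j|/h\Big)\Big]\leq C(uvn)^{-1/2}.
\]
\end{lemma}

\begin{proof}
At the cost of a constant, assume $n\geq9$ and $u,v\leq n/3$. Cut the walk into three independent pieces of nearly equal length. Its maximum is at most the sum of their ranges. The reflection principle and the Gaussian bound for binomial coefficients give
\[
\Prob\big(S_{n'}=k',\ \max_{j\leq n'}|S_j|\geq R\big)\leq Cn'^{-1/2}\rme^{-cR^2/n'}.
\]
So the middle piece contributes $Cn^{-1/2}$, whatever the other two do. We also have
\[
\Prob\big(\min_{j<u}S_j\geq0,\ \max_{j<u}S_j\geq R\big)\leq Cu^{-1/2}\rme^{-cR^2/u}.
\]
For $R\leq4\sqrt u$ this is the ballot estimate. For larger $R$ the walk must reach $R/2$ before $-1$, which has probability at most $2/R$, and then climb a further $R/2-1$ within $u$ steps. The remaining steps of the first piece are unconstrained, so this piece contributes $Cu^{-1/2}$. By time reversal the last contributes $Cv^{-1/2}$.
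\end{proof}

\subsection{Bounding the terms of the expansion}

\begin{proposition}\label{prop:bound}
Let $\zeta\geq1$ and $\zeta\ell\leq ch^2/(1+T_N)$. Multiply the absolute value of each term of $\Psi$ by $\zeta^n\exp\big(cH/((1+T_N)h)\big)$, where $n$ is the number of marks and $H$ the greatest height. The resulting sum is at most $C^m\Omega$.
\end{proposition}

\begin{proof}
Attach to a path the walk $S$ that makes the same unmarked steps, and the step $0$ at marked times. The weight of the unmarked steps is $2^n$ times the probability of $S$. Let $j=\lfloor\max|S|/h\rfloor$, let $K$ be the sum of $|k|$ over the hot pairs, and put $B=(j+1)h+K$. Call a pair \emph{open} between its two jumps. The height is $S$ minus the sum of $k$ over the open pairs. Hence at all times
\begin{equation}\label{eq:open}
\text{height}+\sum_{\text{open cold pairs}}k\ \leq\ B.
\end{equation}

For a set $\cM$ of times let $u_i$ be the position of its first element in block $i$, and $v_i$ the position of its last element counted from the end of that block. Put $u_i=v_i=\ell_i$ if there is none, and define $\chi(\cM)=\prod_i\ell_i(u_iv_i)^{-1/2}$. Fix the set $\cM$ of marks, all the jumps, and $j$. By Lemma \ref{lem:walk}, applied in each block, the admissible walks have probability at most
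\begin{equation}\label{eq:prob}
C^m\rme^{-j}\chi(\cM)\prod_i\ell_i^{-3/2}.
\end{equation}
We have $\chi(\cM\cup\cM')\leq\chi(\cM)\chi(\cM')$. Summing over the first and last elements in each block gives, for $s\geq0$,
\begin{equation}\label{eq:chi}
\sum_\cM\chi(\cM)s^{|\cM|}\leq\prod_i\big(1+4s\ell_i+4s^2\ell_i^2\rme^{s\ell_i}\big)\leq\rme^{Cs\ell}.
\end{equation}
In particular $\sum_{|\cM|=n}\chi(\cM)\leq(C\ell/n)^n$.

Now fix $j$, the hot pairs, and the times of the other marks, and read those marks in order. By \eqref{eq:open}, a stay has further weight at most $|1-g|(B+1)$ in absolute value. A cold pair can be opened in at most $B$ ways. We charge its weight $gk$ when it is closed, and the possible closings have total weight at most $gB$. So each of these marks contributes at most $C\zeta(B+1)/h^3$. We sum over their times by \eqref{eq:chi} and use $H\leq B$. For small $c$ the result is at most
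\[
\exp\Big(\frac{Cc(B+1)}{(1+T_N)h}\Big)\leq C\rme^{j/2}\rme^{K/2\tau}.
\]
In view of \eqref{eq:prob}, the sum over $j$ converges.

It remains to sum over the hot pairs, of which there are none if $\tau=0$. We have
\[
\sum_{k\neq0}\frac{|k|\rme^{|k|/2\tau}}{\rme^{|k|/\tau}-1}\leq C\tau^2,
\]
and $2r$ times can be paired in at most $(2r)^r$ ways. So $r$ hot pairs contribute at most $(2r)^r(C\zeta\ell\tau/rh^3)^{2r}\leq(C/r)^r$, which is summable.
\end{proof}

\subsection{The main contribution}

\begin{proposition}\label{prop:limit}
Under the hypotheses of Theorem \ref{thm:moments}, $\Psi\to\Phi_{\beta,T}(t_1,\dots,t_m)$. Insert \eqref{eq:G} into \eqref{eq:Phi}, and count each time variable as a mark. With $t=\sum t_i$, the terms with at least $n\geq0$ marks have absolute sum at most
\begin{equation}\label{eq:marks}
C^m\big((1+T)t/c\big)^n\prod_it_i^{-3/2}.
\end{equation}
\end{proposition}

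\begin{proof}
Consider the terms with at most $n_0$ marks and $H\leq h/\delta$, whose marks are at distance at least $\delta h^2$ from each other and from the ends of blocks. The other terms are uniformly small if $n_0$ is large and then $\delta$ is small. For the first two conditions this is Proposition \ref{prop:bound}. For the third it follows from the same proof, because the singularities of $\chi$ are integrable, so that the excluded sets of $n\leq n_0$ times have $\sum\chi(\cM)=o(\ell^n)$ as $N\to\infty$ and then $\delta\to0$.

The total weight of $u$ unmarked steps from $k$ to $k'$ is $\Prob(S_u=k'-k)-\Prob(S_u=k'+k+2)$. Put $u=4sh^2$, $k=hx$ and $k'=hx'$. By Stirling's formula this weight is $h^{-1}(p_s(x,x')+o(1))$. If $k=0$ it is $h^{-2}(p_s(\circ,x')+o(1))$, and if $k=k'=0$ it is $h^{-3}(p_s(\circ,\circ)+o(1))$. These estimates are uniform on the retained terms, which therefore form Riemann sums.

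In each block the powers of $h$ from these kernels and from the sums over heights cancel the factor $h^3$. The sum over the time of a mark, with its factor $\varepsilon$, becomes $\rmd s/(gh)$. So a stay gives $(1/g-1)x\,\rmd s$, and a pair gives $g^{-1}k(1-\rme^{-k/T})^{-1}\rmd k\,\rmd s\,\rmd s'$. These are the weights in \eqref{eq:G} and \eqref{eq:Phi}. The bound \eqref{eq:marks} follows from Fatou's lemma and Proposition \ref{prop:bound}, with $\zeta$ as large as that proposition allows.
\end{proof}

\subsection{Comparison with the exact operator}

\begin{proposition}\label{prop:compare}
Fix $m$. Uniformly for $\ell_i\geq1$ with $\ell\leq ch^2/(1+T_N)$,
\[
\E^\circ\prod_{i=1}^m\Sigma_{\ell_i}=\Psi+o(\Omega),\qquad\E^\circ\sum_jf(x_j)^\ell=O(N^2).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: expansion of the operator.} For $1\leq\rho\leq CN^{3/4}$, let $L_\rho$ be $L$ on $\cG_\rho$ and $0$ on its orthogonal complement. Replace $L$ by $L_\rho$ in \eqref{eq:YL}, \eqref{eq:X}, \eqref{eq:Theta} and $M_*$. This changes nothing on $\cG_\rho$, and $\|L_\rho\|\leq C\rho$. The operators $Z$ and $\Theta$ are then given by Neumann series and preserve every $\cG_{\rho'}$. Up to errors of norm $O(N^{-1}+\rho^2N^{-2})$,
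\[
Z=z+\frac{1-2z}\nu L_\rho,\qquad\Theta=\theta y^*+\frac{(1-\theta)y^*L_\rho-\theta L_\rho y^*}\nu.
\]
Put $b_1=z(1-\theta)$, $b_2=\theta(1-z)$ and $b=\sqrt{b_1b_2}$, so that $\xi_\pm=b_1+b_2\pm2b$. Conjugation by $(-b)^{\deg}$ replaces $y,y^*$ by $-by,-y^*/b$ and does not affect \eqref{eq:eigen}. After it, the leading part of $X$ is
\[
X_0=b_1+b_2-b(y+y^*)+b\big((\gamma_2-\gamma_1)\Pi-\gamma_1\gamma_2\Pi y^*\big),\qquad\gamma_1=\frac{b_2}b,\quad\gamma_2=\frac{z\theta}b.
\]
Since $z-\theta=\alpha_1/\nu$ and $1-z-\theta=\alpha_2/\nu$, both $\gamma_i$ lie in $(0,1-c)$. Hence $\cR=(1-\gamma_1y^*)(1+\gamma_2y^*)$ has an inverse which is a power series in $y^*$ with geometrically decaying coefficients. The last term of $X_0$ is $b[\cR,y]$, and $\cR\Pi=\Pi$. Therefore
\[
X_0':=\cR X_0\cR^{-1}=b_1+b_2-b(y+y^*),\qquad f(X_0')=M_0.
\]
Next, we have the factorisations
\[
X_0'=b_1(1-\gamma_1y^*)(1-\gamma_1y),\qquad1-X_0'=(1-z)(1-\theta)(1+\gamma_2y^*)(1+\gamma_2y).
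\]
Using $\Pi(1+\gamma_2y^*)^{-1}y=-\gamma_2\Pi(1+\gamma_2y^*)^{-1}$ and $1+\gamma_1\gamma_2=1/(1-\theta)$, we get
\[
N\,\Pi\cR^{-1}X_0'(1-X_0')=Nz(1-z)(1-\theta)\,\Pi=h^3\xi_-(1-\xi_-)\,\Pi.
\]

Define $M=\cR f(X)\cR^{-1}$ and $\sC=h^{-3}\sS\,\omega(X)\cR^{-1}$. The $i$th factor in \eqref{eq:eigen} becomes $h^3\sC M^{\ell_i}\Pi$. We have shown that $\|\sC-\Pi\|\leq C\rho/N$ and
\begin{equation}\label{eq:M}
M=M_0+\frac1N\sum_jc_jW_jL_\rho W_j'+O\Big(\frac1N+\frac{\rho^2}{N^2}\Big).
\end{equation}
Here $W_j,W_j'$ are words in $y,y^*$, whose lengths satisfy $\sum|c_j|(1+|W_j|+|W_j'|)\leq C$.

To find $\sum c_j$, put $y=y^*=1$ and treat $L_\rho$ as a number. Then $\cR$ cancels, and $L_\rho$ acts as an increment of $n=gN$ in $z$ and $\theta$, with $\alpha_1,\alpha_2$ fixed. The operator $X$ becomes $b_1(n)+b_2(n)-b-b_1(n)b_2(n)/b$, with $b$ held fixed, and its derivative is $\rmd\xi_-/\rmd n$. Write $z=\sin^2\varphi$ and $\theta=\sin^2\psi$. Then $\xi_-=\sin^2(\varphi-\psi)$, $4b=\sin2\varphi\sin2\psi$, $\rmd\varphi/\rmd n=\nu^{-1}\cot2\varphi$ and $\rmd\psi/\rmd n=\nu^{-1}\cot2\psi$. So
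\begin{equation}\label{eq:eps}
\frac1N\sum_jc_j=-\frac1{4b}\frac{\rmd\xi_-}{\rmd n}=\frac{\xi_-(1-\xi_-)}{4\nu b^2}=\varepsilon.
\end{equation}

For the Calogero gas, conjugate by $(gN)^{\deg/2}$ and take $\cR=1$. Then $M=M_0+\varepsilon y^*(L_\rho+g-1)$ and $\sC=\sS/N$, so the same conclusions hold. In both cases $M$ and $\sC$ map each $\cG_{\rho'}$ into $\cG_{\rho'+2}$.

\emph{Step 2: choice of the truncation.} Fix $\lambda$ with $|\lambda|\leq N^{3/4}$. The truncation does not alter \eqref{eq:eigen} if $\rho\geq r(\lambda)+\ell+2m$. We claim that using
\[
\rho_\lambda=2r(\lambda)+h(\log N)^{3/4}
\]
instead causes an error smaller than any power of $N$.

Let $\varrho$ act on $\cV_\mu$ as $r(\mu)$, put $\eta=\sqrt{\log N}/h$, and consider the weighted norm $\|\rme^{\eta\varrho}F\|$. By Lemma \ref{lem:decomp}, $\rme^{\eta\varrho}M_0\rme^{-\eta\varrho}=M_0+\eta K+O(\eta^2)$ with $K$ bounded and skew-symmetric. Since $0\leq M_0\leq1$ and $\langle F,KF\rangle=0$,
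\[
\|(M_0+\eta K)F\|^2\leq\|M_0F\|^2+\|(1-M_0)F\|^2+2\eta^2\|KF\|^2\leq(1+C\eta^2)\|F\|^2.
\]
If an operator $O$ maps each $\cG_{\rho'}$ into $\cG_{\rho'+2}$, its weighted norm is at most $\rme^{2\eta}\|O\|$. This is the maximum principle for $s^{\varrho-2}Os^{-\varrho}$ on $|s|\geq1$. So $M$ has norm at most $1+C\eta^2+C\rho/N$, and $\sC$ is bounded, with or without the weight.

The operators truncated at $\rho$ and at $2\rho$ agree on $\cG_{\rho-2}$. Exchange them one at a time. For $\rho\geq\rho_\lambda$, the two values of \eqref{eq:eigen} differ by at most
\[
C^mh^{3m}(\ell+m)\exp\big(C\ell\eta^2+C\ell\rho/N-\eta(\rho-r(\lambda))\big)\leq\exp\big(-\tfrac14(\log N)^{5/4}\big)
\]
when $N$ is large. Only $O(\log N)$ doublings are needed, which proves the claim. The same argument applies to $M_*$, and to $\omega$ replaced by $1$.

\emph{Step 3: comparison in one eigenstate.} Take $\rho=\rho_\lambda$ and $\delta=C\rho/N$, and put $\nabla=(1-M_0)^{1/2}$. On the range of $\Pi$ the spectral measure of $M_0$ is the semicircle law on $[0,1]$. Thus
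\[
\|M_0^u\Pi\|\leq C(u+1)^{-3/4},\quad\|\nabla M_0^u\Pi\|\leq C(u+1)^{-5/4},\quad\|\nabla M_0^u\|\leq C(u+1)^{-1/2}.
\]
Let $\|O-M_0\|\leq\delta$. The two telescoping expansions of $O^u-M_0^u$ give, in turn,
\begin{equation}\label{eq:decay}
\|O^u\Pi\|\leq C(u+1)^{-3/4}\rme^{C\delta u},\qquad\|\nabla O^u\Pi\|\leq C(u+1)^{-5/4}\rme^{C\delta u}.
\end{equation}
This applies to $M$, $M^*$ and $M_*$.

We have $\|(1-y^*)F\|\leq\|(1-y)F\|=2\|\nabla F\|$. Hence $\|(W-1)F\|\leq2|W|\,\|\nabla F\|$ for every word $W$. By \eqref{eq:M} and \eqref{eq:eps},
\[
|\langle F,(M-M_*)F'\rangle|\leq C\delta\big(\|\nabla F\|\|F'\|+\|F\|\|\nabla F'\|\big)+C(N^{-1}+\delta^2)\|F\|\|F'\|.
\]
Insert this and \eqref{eq:decay} into $M^{\ell_i}-M_*^{\ell_i}=\sum_uM^u(M-M_*)M_*^{\ell_i-1-u}$, and use $\|\sC-\Pi\|\leq\delta$. We obtain
\[
\|\sC M^{\ell_i}\Pi-\Pi M_*^{\ell_i}\Pi\|\leq C\ell_i^{-3/2}\rme^{C\delta\ell_i}\big(\delta\ell_i^{3/4}+\ell_i/N+\delta^2\ell_i\big).
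\]
Also $\|\Pi M_*^{\ell_i}\Pi\|\leq C\ell_i^{-3/2}\rme^{C\delta\ell_i}$ by \eqref{eq:decay}, and so a bound of this form holds for $\sC M^{\ell_i}\Pi$ too. The last bracket is at most $C(\rho/h)^2N^{-1/6}$. Hence the two products of $m$ factors differ in norm by at most $C^m\Omega N^{-1/6}(\rho/h)^2\rme^{C\delta\ell}$. For small $c$, independent of $m$, this is at most
\[
\Omega\,N^{-1/6+o(1)}\exp\Big(\frac{r(\lambda)}{4(1+T_N)h}\Big).
\]

\emph{Step 4: averaging.} By \eqref{eq:r} the last exponential has mean $O(h^{1/4})=O(N^{1/12})$. So the average error is $o(\Omega)$. The terms of $\Psi$ with $|\lambda|>N^{3/4}$ contribute at most
\[
h^{3m}\sum_{d>N^{3/4}}\exp\big(3\sqrt d-d/\tau+C\ell(d+\ell)/N\big)=o(1).
\]
The conditioning changes the normalisation by a factor $1+o(1)$, and $\Psi=O(\Omega)$ by Proposition \ref{prop:bound}. This proves the first assertion. With $\omega$ replaced by $1$ and $m=1$, the truncated form of \eqref{eq:eigen} is at most $CN\rme^{C\delta\ell}$. Averaging gives the second.
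\end{proof}

Propositions \ref{prop:limit} and \ref{prop:compare} together prove Theorem \ref{thm:moments}.

\section{Proof of the main result}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Absolute convergence of \eqref{eq:Phi} is contained in \eqref{eq:marks}. We work with either gas, under $\E^\circ$. Let $\ell(t)=2\lfloor2th^2\rfloor$, so that all terms of $\Sigma_{\ell(t)}$ are non-negative. Below, $t$ and $\sum t_i$ are less than half the bound in Theorem \ref{thm:moments}.

\emph{Tightness.} In the Jacobi gas, a particle below $\xi_-/2$ would contribute at least $\rme^{c\ell(t)}$ to $\sum f(x_j)^{\ell(t)}$. By Proposition \ref{prop:compare}, with probability tending to one there is no such particle. The weight $\omega$ is then bounded below at all particles with $a\geq-A$, for fixed $A$ and large $N$, by a constant independent of $A$. Now $f=1+a/(4h^2)$ and $\E^\circ\Sigma_{\ell(t)}$ is bounded. So the number of rescaled particles in $[-A,\infty)$ is tight, and the probability of a particle above $A$ is at most $O(\rme^{-tA})+o(1)$. Along a subsequence the particles converge in law, on every half-line, to a locally finite point process $\{a_j\}$ that is bounded above.

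\emph{Laplace transforms.} For bounded $a$ we have $\omega f^{\ell(t)}\to\rme^{ta}$ uniformly. The part of $\Sigma_{\ell(t)}$ with $a>A$ is at most $(\rme^{-tA}+o(1))\Sigma_{\ell(2t)}$. The part with $a<-A$ and $f>0$ is at most $(\rme^{-tA/2}+o(1))\Sigma_{\ell(t/2)}$. The part with $f\leq0$ is at most
\[
\sum_j\omega(x_j)f(x_j)^{\ell(t)}(1-f(x_j))^2=\Sigma_{\ell(t)}-2\Sigma_{\ell(t)+1}+\Sigma_{\ell(t)+2},
\]
whose mean tends to zero by Theorem \ref{thm:moments}. Hence the $\Sigma_{\ell(t_i)}$ converge jointly in law to the sums $\sum_j\rme^{t_ia_j}$. Their product is bounded in $L^2$, again by Theorem \ref{thm:moments}. This proves \eqref{eq:laplace} for the subsequential limit.

\emph{Uniqueness.} For each $m$, the left-hand side of \eqref{eq:laplace} is the Laplace transform of the $m$th moment measure. Its values on an open set determine that measure. By \eqref{eq:marks},
\[
\E\,\#\{j:a_j\geq-A\}^m\leq\rme^{tA}\,\Phi_{\beta,T}(t/m,\dots,t/m)\leq\rme^{tA}C^m(m/t)^{3m/2}.
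\]
So for continuous $F\geq0$ of compact support, the moments $\mu_m$ of $\sum F(a_j)$ satisfy $\sum\mu_m^{-1/2m}=\infty$. By Carleman's criterion on the half-line they determine its law. Thus \eqref{eq:laplace} determines the point process, and all subsequential limits, for both gases, coincide. The constant $c_\beta$ may be taken from the Calogero gas.

\emph{Infinitely many points.} The term of \eqref{eq:Phi} without marks is $\prod(2\sqrt\pi\,t_i^{3/2})^{-1}$. By \eqref{eq:marks} with $n=1$ and $m=1,2$, we have $2\sqrt\pi\,t^{3/2}\sum\rme^{ta_j}\to1$ in $L^2$ as $t\to0$. So there are infinitely many points almost surely. Convergence on half-lines now gives joint convergence of the ordered points.
\end{proof}

\section{Explicit formulae}\label{sec:explicit}

\subsection{Small values of $t$}

\begin{proposition}\label{prop:small}
As $t\to0$,
\[
\E\sum_j\rme^{ta_j}=\frac1{2\sqrt\pi\,t^{3/2}}\Big(1+\frac{\sqrt\pi}2\Big(\frac2\beta-1\Big)t^{3/2}+\frac{\pi^2T^2}{3\beta}\,t^2+O(t^3)\Big).
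\]
\end{proposition}

\begin{proof}
Terms with three or more marks have relative size $O(t^3)$ by \eqref{eq:marks}. By Brownian scaling, so do the terms with two stays or one cold pair. For the others we integrate against $\rme^{-\kappa^2t}\rmd t$. Then $p_t(\circ,x)$ becomes $\rme^{-\kappa x}$, and $p_t(x,x')$ becomes $(\rme^{-\kappa|x-x'|}-\rme^{-\kappa(x+x')})/2\kappa$.

A single stay gives $(2/\beta-1)/4\kappa^2$, which is the transform of $(2/\beta-1)/4$. For $k>0$, the jumps $-k,k$ give $\rme^{-2\kappa k}/8\kappa^3$, and the jumps $k,-k$ give $(2-\rme^{-2\kappa k})/8\kappa^3$. Their sum is the transform of $t^{1/2}/(2\sqrt\pi)$. It is multiplied by
\[
\frac2\beta\int_0^\infty\frac{k\,\rmd k}{\rme^{k/T}-1}=\frac{\pi^2T^2}{3\beta}.\qedhere
\]
\end{proof}

For $\beta=2$ this agrees with the finite-temperature Airy kernel of \cite{Johansson}, for which the bracket equals $\rme^{t^3/12}\pi Tt/\sin(\pi Tt)$.

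\begin{proof}[Proof of Corollary \ref{cor:main}]
At $\cT=0$ the Calogero gas is the Gaussian $\beta$-ensemble, whose edge limit is Airy$_\beta$ \cite{RRV}. Theorem \ref{thm:main} holds along every sequence $T_N\to T$, so a diagonal argument gives continuity. Proposition \ref{prop:small} recovers $T$ from the law.
\end{proof}

\subsection{The tail and the Gumbel limit}

\begin{proof}[Proof of Theorem \ref{thm:tail}]
We use the Calogero gas with $\cT=TN^{1/3}$ and $g\geq1$. Constants are uniform for $T\geq T_0>0$, and $N\to\infty$ before any other limit is taken.

The Hamiltonian is $\sum(-\partial_i^2+x_i^2/4)+2g(g-1)\sum_{i<j}(x_i-x_j)^{-2}$, with partition function
\[
\cZ_N=q^{N/2+gN(N-1)/2}\prod_{j=1}^N(1-q^j)^{-1}.
\]
Let $\mu$ be the measure on loops of duration $1/\cT$ associated with $-\partial^2+x^2/4$. By the Feynman--Kac formula, the gas is the time zero section of $N$ loops with law
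\[
\frac1{N!\,\cZ_N}\prod_{i<j}\Gamma(\gamma_i,\gamma_j)\prod_i\mu(\rmd\gamma_i).
\]
This law is invariant under rotation of time. Measure space in the variable $a$, and rescale time to $[0,1/T]$. Then
\[
\Gamma(\gamma,\gamma')=\mathbf 1\{\gamma,\gamma'\text{ do not meet}\}\exp\Big(-2(g-1)\int_0^{1/T}\frac{\rmd s}{(\gamma(s)-\gamma'(s))^2}\Big)\in[0,1].
\]
For fixed $k$ we have $\cZ_{N-k}/\cZ_N\sim q^{-gNk}$. So, up to a factor $1+o(1)$, the $k$th factorial moment measure of the loops is $(q^{-gN}\mu)^{\otimes k}$ multiplied by
\begin{equation}\label{eq:defect}
\prod_{i<j\leq k}\Gamma(\gamma_i,\gamma_j)\ \E'\prod_{i\leq k}\prod_j\Gamma(\gamma_i,\gamma_j')\ \leq1.
\end{equation}
Here the $\gamma_j'$ form the gas of $N-k$ loops at the same temperature.

By Mehler's formula, the starting point $x$ has $\mu$-density
\[
\big(4\pi\sinh(1/\cT)\big)^{-1/2}\exp\big(-\tfrac12x^2\tanh(1/2\cT)\big).
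\]
Under $q^{-gN}\mu$, the density of the rescaled starting point therefore converges to
\[
\iota(a)=\sqrt{\frac{gT}{4\pi}}\exp\Big(\frac g{12T^3}-\frac{ga}T\Big),
\]
and is at most $2\iota(a)$ on $\R$ for large $N$. Given the starting point $a$, the displacement of the loop is a Gaussian process. Its mean is at most $(2+|a|N^{-2/3})/8T^2$ in absolute value. Its centred part has supremum exceeding $v$ with probability at most $C\rme^{-cTv^2}$.

We also need a bound deep inside the gas. Propositions \ref{prop:bound} and \ref{prop:compare}, with $m=1$ and even $\ell\asymp h^2/v$, give
\begin{equation}\label{eq:count}
\E'\,\#\{j:\gamma_j'(s)\geq-v\}\leq Cv^{3/2},\qquad v\geq T.
\end{equation}
The bound is trivial for $v\geq ch^2$. The states with $|\lambda|>N^{3/4}$ do not affect it, since they have probability $o(1/N)$.

Let $\gamma$ stay within a distance $R$ of a level $A\geq0$, and let $D\geq\max\{T,2R\}$. We claim that
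\begin{equation}\label{eq:claim}
\limsup_{N\to\infty}\E'\sum_j\big(1-\Gamma(\gamma,\gamma_j')\big)\leq C_R\big(D^{-1/2}+\iota(A-D)\big).
\end{equation}
By \eqref{eq:defect} with $k=1$ and the displacement bound, the expected number of loops that visit $[A-R-1,A+R+1]$ is at most $C_R\,\iota(A)$. For every other loop,
\[
1-\Gamma(\gamma,\gamma')\leq C\int_0^{1/T}\min\{1,(\gamma(s)-\gamma'(s))^{-2}\}\,\rmd s.
\]
At each time, the particles above $A-D$ have density at most $C\iota(A-D)$, and contribute at most that order to the sum of the integrands. Those below $A-D$ contribute at most $CD^{-1/2}$, by \eqref{eq:count} and a dyadic decomposition. This proves \eqref{eq:claim}. The conditional probability that a loop moves further than $R$ from its starting point tends to zero as $R\to\infty$, uniformly in $T\geq T_0$.

Fix $T$, let $A\to\infty$ and take $D=A/2$. Then the mean number of particles above $A$ is $(1+o(1))\int_A^\infty\iota$. By \eqref{eq:defect}, its second factorial moment is at most $(\int_A^\infty\iota)^2$. The Bonferroni inequalities give \eqref{eq:tail}.

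Finally let $T\to\infty$, with $D=T$ and
\[
A=\frac Tg\Big(u+\log\frac{T^{3/2}}{\sqrt{4\pi g}}\Big).
\]
Then $\iota(A)\,\rmd A=(1+o(1))\rme^{-u}\rmd u$ and $\iota(A-D)=O(1/T)$. Loops started at distinct values of $u$ are at a distance of order $T$ from each other. With \eqref{eq:claim}, this shows that the mean of \eqref{eq:defect} over the displacements tends to $1$. By dominated convergence, the factorial moments of the number of particles above $A$ tend to $\rme^{-ku}$, and are at most $(1+o(1))^k\rme^{-ku}$. Inclusion--exclusion gives the limit $\exp(-\rme^{-u})$.
\end{proof}

\end{document}
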